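\documentclass[11pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\E{{\mathbb E}}
\def\C{{\mathcal C}}
\def\N{{\mathcal N}}
\def\<{{\langle}}
\def\>{{\rangle}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dist}{dist}

\title[The linear $A_2$ bound and the Carleson operator]{Failure of the Linear $A_2$ Bound for the Carleson Operator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Carleson operator, unlike the Hilbert transform, obeys no bound on $L^2(w)$ that is linear in the $A_2$ characteristic of $w$. For every large $Q$ we construct a weight with $[w]_{A_2}\le Q$ for which even the restricted weak type $(2,2)$ norm is at least a constant times $Q\sqrt{\log Q}$, both on the line and on the circle. The proof nests many examples of Kolmogorov type, of increasing strength, in such a way that they all share one block of binary digits.
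\end{abstract}

\maketitle

\section{Introduction}

Carleson \cite{carleson} proved in 1966 that the Fourier series of a square integrable function converges almost everywhere, and Hunt \cite{hunt} extended the theorem to $L^p$ for $p>1$. Both results rest on estimates for a maximally modulated Hilbert transform, now called the Carleson operator. The later proofs of Fefferman \cite{fefferman} and of Lacey and Thiele \cite{lt} made this operator the model case of \textit{time-frequency analysis}.

The weighted theory began with Hunt and Young \cite{hy}. They showed that the Carleson operator is bounded on $L^p(w)$ for every $w\in A_p$, the same class as for the Hilbert transform. Do and Lacey \cite{dolacey} treated variation norms. Do and Lewers \cite{dolewers} proved a weighted form of the generalized Carleson embedding of Do and Thiele \cite{dt}, as a step toward a weighted outer measure theory of modulation invariant operators. Sparse domination has produced further weighted estimates \cite{cdo,ddu}. A basic question behind this work is what modulation invariance costs in the presence of a weight. For the Carleson operator no weights are lost, so the question concerns the size of the norm.

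For Calder\'on--Zygmund operators this size is known. Petermichl \cite{petermichl} proved that the norm of the Hilbert transform on $L^2(w)$ is $O([w]_{A_2})$, and Hyt\"onen \cite{hytonen} proved the same linear bound for all such operators. It also holds for maximal truncations \cite{hlm}. Since modulations are isometries of $L^2(w)$, it holds uniformly for the individual Fourier partial sums.

For the Carleson operator, Lerner \cite{lerner} and Di Plinio and Lerner \cite{dl} showed that the norm on $L^p(w)$ is linear in $[w]_{A_q}$ whenever $1\le q<p$, just as for the Hilbert transform. When $q=p=2$ the best published bound is $O([w]_{A_2}^2)$. It is due to Di Plinio and Fragkos \cite{df}, who removed an iterated logarithm from the estimate in \cite{dl}. To our knowledge, the only lower bound on record is the linear one inherited from the Hilbert transform. We prove here that the linear bound is false.

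\subsection{The Carleson Operator and Main Result}
The Carleson operator on the line is
$$\C f(x)=\sup_{\xi\in\R}\Big|\,\mathrm{p.v.}\int_\R \frac{e^{i\xi y}f(y)}{x-y}\,dy\Big|.$$
Writing $\<g\>_I$ for the average of $g$ over an interval $I$, the $A_2$ characteristic of a weight $w$ is
$$[w]_{A_2}=\sup_I\ \<w\>_I\,\<w^{-1}\>_I .$$

\begin{theorem}\label{t.main}
There is $c>0$ such that for every sufficiently large $Q$ there are a weight $w$ on $\R$ with $[w]_{A_2}\le Q$ and a bounded set $F$ of positive measure satisfying
\begin{equation}\label{e.main}
\|\C 1_F\|_{L^{2,\infty}(w)}\ \ge\ c\,Q\sqrt{\log Q}\ \|1_F\|_{L^2(w)} .
\end{equation}
The same statement holds on the circle, with $\C f$ replaced by the maximal Fourier partial sum $\sup_{N\ge0}|S_Nf|$.
\end{theorem}

Thus the linear $A_2$ bound fails in the strong, weak and restricted weak senses. The same is then true of any operator that dominates $\C$ pointwise, such as the polynomial Carleson operator.

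The strong type bound already fails for reciprocals of $A_1$ weights, although it is linear for $A_1$ weights themselves \cite{lerner,dl}. This comes from an unweighted statement, in which $M$ denotes the Hardy--Littlewood maximal operator.

\begin{theorem}\label{t.dual}
There is $c>0$ such that for every sufficiently large $Q$ there is a probability density $\mu\le e^Q$ on $[0,1]$ with
\begin{equation}\label{e.dual}
\int_{[0,1]\cap\{\mu=0\}}\frac{(\C\mu)^2}{M\mu}\,dx\ \ge\ c\,Q\log Q .
\end{equation}
Moreover, there is a weight $w$ with $[w^{-1}]_{A_1}\le Q$ and
$$\|\C\mu\|_{L^2(w)}\ge c\,Q\sqrt{\log Q}\,\|\mu\|_{L^2(w)}.$$
\end{theorem}

With the Hilbert transform in place of $\C$, the integral in \eqref{e.dual} is $O(Q)$; see Remark~\ref{r.hilbert}. We do not determine the exact order of the $L^2(w)$ norm of $\C$. Theorem~\ref{t.main} and \cite{df} place its supremum over $[w]_{A_2}\le Q$ between constant multiples of $Q\sqrt{\log Q}$ and $Q^2$.

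The closest earlier work concerns divergence of Fourier series near $L^1$. (On the side of convergence, see the recent preprint \cite{openai} on $L\log L$.) Placing masses slightly off a lattice and testing them against frequencies in the dual lattice goes back to Kolmogorov \cite{kolmogorov}. Konyagin \cite{konyagin} obtained densities of height $e^{n}$ whose Carleson function has size about $\sqrt{n/\log n}$ on a large set, and Bochkarev \cite{bochkarev} obtained $\sqrt n$ for the Walsh system. We use two further known devices. Comparing two binary words by hashing their prefixes is standard in communication complexity; see for instance \cite{aw}. Building $A_1$ weights from maximal functions is due to Coifman and Rochberg \cite{cr}.

A single example of strength $t$ and height $e^n$ gives a weighted norm of about $t\sqrt n$, with $[w]_{A_2}$ about $n$. So even $t=\sqrt n$ only reproduces the linear rate. The new point is that many examples can share the same height. We nest examples of strengths $t_1\le\dots\le t_m$ and record all of them in one block of $O(n)$ binary digits. Their contributions add in $\ell^2$. An example is not disturbed by the earlier ones, which only contribute a unimodular factor. It tolerates the later ones as long as $t_l(t_l+\dots+t_m)\lesssim n$. This constraint allows $\sum_l t_l^2$ to be as large as $n\log n$.

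\subsection{Structure of Paper}
Section~\ref{s.setup} constructs the nested intervals and records the estimates for the Hilbert kernel and for weights that we need. Section~\ref{s.phase} chooses the frequencies and proves the key phase estimate. Theorem~\ref{t.main} is proved in Section~\ref{s.main} and Theorem~\ref{t.dual} in Section~\ref{s.dual}. Neither proof uses any time-frequency estimate.

\subsection{Notation}
We write $e(\theta)=e^{2\pi i\theta}$. The notation $X\lesssim Y$ means $X\le CY$ with an absolute constant $C$. The operator $M$ is uncentered, so $|\{Mg>\lambda\}|\le 2\|g\|_1/\lambda$. The interval $3I$ has the same center as $I$ and three times its length. For a weight $w$ we put $w(E)=\int_E w$ and
$$[w]_{A_1}=\sup_I\frac{\<w\>_I}{\operatorname{ess\,inf}_I w},\qquad \|G\|_{L^{2,\infty}(w)}=\sup_{\lambda>0}\lambda\, w(\{|G|>\lambda\})^{1/2}.$$
Note that $[w^{-1}]_{A_2}=[w]_{A_2}\le[w]_{A_1}$. Integrating the distribution function gives
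\begin{equation}\label{e.kolm}
\int_E|G|\,w\le 2\,w(E)^{1/2}\,\|G\|_{L^{2,\infty}(w)} .
\end{equation}

\section{Nested Intervals and $A_1$ Weights}\label{s.setup}

\subsection{Nested intervals}\label{subs.tree}
Fix a large integer $n$ and put $K=256$.

\begin{definition}
A sequence of integers $256\le t_1\le\dots\le t_m$ is \textbf{admissible} if
\begin{equation}\label{e.adm}
t_l\,(t_l+t_{l+1}+\dots+t_m)\le 2n,\qquad 1\le l\le m.
\end{equation}
\end{definition}

Fix an admissible sequence, and put
$$T_0=0,\qquad T_l=t_1+\dots+t_l,\qquad \Sigma=t_1^2+\dots+t_m^2 .$$
By \eqref{e.adm} we have $m\le T_m\le n$. A \textit{word of generation $l$} is an element of $\{0,1\}^{T_l}$. Its initial segment of generation $i\le l$ is denoted $u^{(i)}$.

Let $J_\emptyset=[0,1)$. Suppose $J_{u'}$ has been defined for a word $u'$ of generation $l-1$. Cut it into $2^{t_l}$ equal half-open intervals $I_u$. Index them from left to right by the extensions $u$ of $u'$ to generation $l$, taken in lexicographic order. Inside $I_u$ we mark two intervals:
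\begin{itemize}
\item $J_u$ is concentric with $I_u$ and has length $|I_u|/K$;
\item $Z_u$ is the second from the left of the eight equal parts of $I_u$.
\end{itemize}
Let $Z^l$ be the union of the $Z_u$ of generation $l$, and let $E$ be the union of the $J_v$ of generation $m$. The sets $Z^1,\dots,Z^m,E$ are pairwise disjoint. For $u$ of generation $l$ we have
\begin{equation}\label{e.sizes}
|I_u|=K^{1-l}2^{-T_l},\qquad |Z^l|=\tfrac18K^{1-l},\qquad |E|=K^{-m}.
\end{equation}

Put $P=2K^m2^{T_m}$. All endpoints of the intervals $I_u,J_u,Z_u$ lie in $P^{-1}\Z$, because $|I_u|/(2K)$ is an integer multiple of $1/P$ in every generation. We call $[j/P,(j+1)/P)$, $j\in\Z$, a \textit{lattice interval}. Since $Z_u$ is at distance at least $|I_u|/8$ from $J_u$ and from the complement of $I_u$,
\begin{equation}\label{e.dist}
\dist(Z_u,E)\ge |I_u|/8\ge 64/P .
\end{equation}

For $u$ of generation $l\ge1$, let $\N(u)$ be the set of words $v$ of generation $m$ with $v^{(l-1)}=u^{(l-1)}$ and $v^{(l)}\ne u$. For such $v$, the sign of $z-y$ is the same for all $z\in I_u$ and $y\in J_v$. We denote it by $\epsilon(u,v)$. It equals $1$ exactly when $u$ has the letter $1$ at the first position where $u$ and $v$ differ.

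A function $\lambda\ge0$ is \textit{balanced} if it vanishes outside $E$ and has integral $2^{-T_m}$ over each $J_v$ of generation $m$. In that case
\begin{equation}\label{e.mass}
\int_{I_u}\lambda=\int_{J_u}\lambda=2^{-T_l}=K^{l-1}|I_u|
\end{equation}
for every $u$ of generation $l$.

The next lemma says that a factor which imitates $\epsilon(u,v)$ destroys the cancellation of the Hilbert kernel over $t_l$ scales.

\begin{lemma}\label{l.kernel}
Let $u$ be a word of generation $l\ge1$. There are numbers $\pi_{u,v}\ge0$, $v\in\N(u)$, with $\sum_v\pi_{u,v}\le6$, such that the following hold for every $z\in Z_u$ and every balanced $\lambda$.
\begin{enumerate}
\item $M\lambda(z)\le 17K^{l-1}$.
\item Suppose that $|\phi|\le1$, and that $|\phi-\epsilon(u,v)|\le\rho_v$ on $J_v\cap\{\lambda>0\}$ for each $v\in\N(u)$. Then
$$\Big|\int\frac{\phi(y)\lambda(y)}{z-y}\,dy\Big|\ \ge\ t_lK^{l-1}\Big(\frac3{16}-\sum_{v\in\N(u)}\pi_{u,v}\,\rho_v\Big).$$
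\end{enumerate}
\end{lemma}

\begin{proof}
An interval $B\ni z$ that meets $E$ has length at least $|I_u|/8$, by \eqref{e.dist}. It meets at most $|B|/|I_u|+2$ of the intervals $I_{u'}$ of generation $l$. By \eqref{e.mass},
$$\int_B\lambda\le K^{l-1}(|B|+2|I_u|)\le17K^{l-1}|B|.$$
This proves (1).

For (2), consider the words $u'\neq u$ of generation $l$ that extend $u^{(l-1)}$. Let $d(u')\ge1$ be the distance between the centers of $I_u$ and $I_{u'}$, in units of $|I_u|$. Since $J_{u'}$ lies in the middle quarter of $I_{u'}$,
\begin{equation}\label{e.zy}
\tfrac38\,d(u')|I_u|\le|z-y|\le2\,d(u')|I_u|,\qquad z\in I_u,\ y\in J_{u'} .
\end{equation}
The values $1,\dots,2^{t_l-1}$ all occur as $d(u')$. No value occurs more than twice, and all values are less than $2^{t_l}$. Hence
$$\frac{t_l}2\le\sum_{u'}\frac1{d(u')}\le2t_l .$$
Let $U(u)=\bigcup_{v\in\N(u)}J_v$. From \eqref{e.mass} and \eqref{e.zy} we get
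\begin{equation}\label{e.near}
\tfrac14\,t_lK^{l-1}\le\int_{U(u)}\frac{\lambda(y)}{|z-y|}\,dy\le6\,t_lK^{l-1},\qquad z\in I_u .
\end{equation}

The rest of $E$ consists of $E\cap J_u$ and the sets $U(u^{(i)})$ with $1\le i<l$. Let $z\in Z_u$. We use \eqref{e.dist} and \eqref{e.mass} on the first set, and \eqref{e.near} for $u^{(i)}$ on the others. Since $t_i\le t_l$ and $t_l\ge256$, this gives
\begin{equation}\label{e.rest}
\int_{E\setminus U(u)}\frac{\lambda(y)}{|z-y|}\,dy\le8K^{l-1}+\sum_{i<l}6t_iK^{i-1}\le\Big(8+\frac{6t_l}{255}\Big)K^{l-1}\le\frac{t_lK^{l-1}}{16}.
\end{equation}

Define
$$\pi_{u,v}=\frac{8\cdot2^{-T_m}}{3\,d(v^{(l)})\,|I_u|\,t_lK^{l-1}} .$$
By \eqref{e.mass}, these numbers sum to $\frac8{3t_l}\sum_{u'}1/d(u')\le6$. By \eqref{e.zy}, replacing $\phi$ by $\epsilon(u,v)$ on $J_v$ changes the integral in (2) by at most $t_lK^{l-1}\pi_{u,v}\rho_v$. After all these replacements, the integral over $U(u)$ is the positive integral in \eqref{e.near}. The lower bound in \eqref{e.near}, together with \eqref{e.rest}, proves (2).
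\end{proof}

\subsection{Weights built from maximal functions}
For $g\ge0$ and an interval $I$, put $g^*_I=\sup_{I'\supset I}\<g\>_{I'}$. Then $g_I^*\le\inf_IMg$. The following lemma is a form of the theorem of Coifman and Rochberg \cite{cr}.

\begin{lemma}\label{l.weights}
Let $A\ge1$ and $0\le g\le e^A$. For every interval $I$,
\begin{equation}\label{e.Mg}
\<Mg\>_I\le8A(1+g_I^*).
\end{equation}
Consequently $1+Mg+Ag$ and $1+g+A^{-1}Mg$ both have $A_1$ characteristic $O(A)$.
\end{lemma}

\begin{proof}
Let $y\in I$. An interval $B\ni y$ is either contained in $3I$, or it satisfies $|B\cup I|\le2|B|$. Hence $Mg\le M(g1_{3I})+2g_I^*$ on $I$. Since $M(g1_{3I})\le e^A$, the weak type inequality gives
$$\int_IM(g1_{3I})\le|I|+\int_1^{e^A}\frac2\lambda\Big(\int_{3I}g\Big)d\lambda\le|I|\,(1+6Ag_I^*).$$
This proves \eqref{e.Mg}.

It follows that the first weight has average $O(A(1+g_I^*))$ on $I$, and it is at least $1+g_I^*$ there. The second weight has average $O(1+g_I^*)$ on $I$, and it is at least $1+g_I^*/A$ there.
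\end{proof}

\section{Phase estimates for random frequencies}\label{s.phase}

We now imitate the sign $\epsilon(u,v)$ by a factor $e(ab)$, where $a$ is an integer that depends on one word and $b$ is a dyadic rational that depends on the other. The number of binary digits available is
$$R=2^{11}n .$$

To each binary word $p$ of length less than $T_m$, including the empty word, attach a random position $h(p)$. These positions are independent and uniformly distributed in $\{1,\dots,R\}$. Expectation over this finite probability space is denoted $\E$.

For a word $u=u_1u_2\cdots$, write $u_{<s}=u_1\cdots u_{s-1}$. For a set $\Delta$ of positions in $u$, define
\begin{equation}\label{e.ab}
a_\Delta(u)=\sum_{s\in\Delta}u_s\,2^{h(u_{<s})-1},\qquad b_\Delta(u)=\sum_{s\in\Delta}(1-u_s)\,2^{-h(u_{<s})} .
\end{equation}
Thus $a_\Delta(u)$ is an integer in $[0,n2^R]$ and $b_\Delta(u)\in2^{-R}\Z$. Both are additive in $\Delta$, and both depend only on the first $\max\Delta$ letters of $u$.

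We use the following sets of positions:
$$\Delta_{<l}=\{1,\dots,T_{l-1}\},\qquad\Delta_l=\{T_{l-1}+1,\dots,T_l\},\qquad\Delta_{\ge l}=\{T_{l-1}+1,\dots,T_m\}.$$
In particular, $\Delta_{\ge1}$ is the set of all positions.

\begin{lemma}\label{l.phase}
Let $u$ be a word of generation $l$ and let $v\in\N(u)$. Define
\begin{align*}
\rho_{u,v}&=10^{-3}+\big|e\big(a_{\Delta_{\ge l}}(v)\,b_{\Delta_l}(u)\big)-\epsilon(u,v)\big|,\\
\rho'_{u,v}&=10^{-3}+\big|e\big(a_{\Delta_l}(u)\,b_{\Delta_{\ge l}}(v)\big)+\epsilon(u,v)\big| .
\end{align*}
Then $\E\rho_{u,v}\le1/100$ and $\E\rho'_{u,v}\le1/100$.
\end{lemma}

\begin{proof}
Let $s_0\in\Delta_l$ be the first position at which $u$ and $v$ differ. By \eqref{e.ab},
$$a_{\Delta_{\ge l}}(v)\,b_{\Delta_l}(u)=\sum_{s\in\Delta_{\ge l}}\ \sum_{s'\in\Delta_l}v_s\,(1-u_{s'})\,2^{h(v_{<s})-h(u_{<s'})-1}.$$
By \eqref{e.adm}, this sum has at most $2n$ terms.

The words $v_{<s}$ and $u_{<s'}$ coincide exactly when $s=s'\le s_0$. The term then equals $v_s(1-u_s)/2$. This is $0$ for $s<s_0$, since $u_s=v_s$, and it is $v_{s_0}/2$ for $s=s_0$. These terms therefore contribute the factor $(-1)^{v_{s_0}}=\epsilon(u,v)$ to the exponential.

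In every other term the two random positions are independent. Their difference $k=h(u_{<s'})-h(v_{<s})$ takes any given value with probability at most $1/R$. The term is an integer if $k<0$, and it lies in $[0,2^{-k-1}]$ if $k\ge0$. Its fractional part therefore has expectation at most
$$R^{-1}\sum_{k\ge0}2^{-k-1}=R^{-1}.$$
Since $|e(\theta)-1|\le2\pi|\theta|$, we conclude that
$$\E\rho_{u,v}\le10^{-3}+2\pi\cdot\frac{2n}R<\frac1{100}.$$

For $\rho'_{u,v}$ the roles of $u$ and $v$ are exchanged. The main factor is then $(-1)^{u_{s_0}}=-\epsilon(u,v)$, and the rest of the argument is the same.
\end{proof}

The term $10^{-3}$ will absorb the effect of replacing a point by a short interval. Indeed, let $a\in[0,n2^R]$ be an integer and let $0<\delta\le n4^{-R}$. If $Py\in b+[0,\delta)+\Z$, then
\begin{equation}\label{e.round}
|e(Pay)-e(ab)|\le2\pi n^22^{-R}\le10^{-3}.
\end{equation}

The numbers $\pi_{u,v}$ of Lemma~\ref{l.kernel} are not random. Hence Lemma~\ref{l.phase} gives
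\begin{equation}\label{e.eighth}
\E\Big(\frac3{16}-\sum_{v\in\N(u)}\pi_{u,v}\,\rho_{u,v}\Big)\ge\frac3{16}-\frac6{100}>\frac18 ,
\end{equation}
and the same holds with $\rho'_{u,v}$ in place of $\rho_{u,v}$.

\section{Proof of Theorem~\ref{t.main}}\label{s.main}

\subsection{Preliminary reductions and observations}\label{subs.reduct}
Let $n=4^k$ with $k\ge16$. We take the nondecreasing sequence $(t_l)$ in which the value $2^j$ occurs exactly $4^{k-j}$ times, for $j=8,\dots,k$. If $t_l=2^j$, then
$$t_l(t_l+\dots+t_m)\le2^j\sum_{i\ge j}2^i4^{k-i}\le2n,$$
so the sequence is admissible. Each value of $j$ contributes $n$ to $\Sigma$. Therefore
\begin{equation}\label{e.Sigma}
\Sigma=(k-7)\,n\gtrsim n\log n .
\end{equation}

It suffices to find $w$ and $F$ such that
\begin{equation}\label{e.goal}
[w]_{A_2}\le C_0n,\qquad\|\C1_F\|_{L^{2,\infty}(w)}\gtrsim(n\Sigma)^{1/2}\,w(F)^{1/2},
\end{equation}
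with $C_0$ absolute. Given $Q$, we then choose $k$ with $C_0n\le Q<4C_0n$.

\begin{remark}
No admissible sequence improves the order in \eqref{e.Sigma}. Writing $\tau_l=t_l+\dots+t_m$, we have
$$\Sigma\le2n\sum_l \frac{t_l}{\tau_l}\le2n(1+\log n).$$
\end{remark}

\subsection{Structure of Proof}
The function $\C1_F$ will be large on $E$, while $F$ is a very thin subset of $Z^1\cup\dots\cup Z^m$. Section~\ref{subs.lower} proves an unweighted lower bound by working with the adjoint of a linearization of $\C$. Section~\ref{subs.weight} constructs the weight as a quotient of two $A_1$ weights that vary on different scales. Section~\ref{subs.end} combines the two to obtain \eqref{e.goal}. Section~\ref{subs.circle} passes to the circle.

\subsection{The unweighted lower bound}\label{subs.lower}
Put $\delta_l=t_l4^{-R}$. For each word $u$ of generation $l$, let
$$F_u=\big\{y\in Z_u:\ Py\in b_{\Delta_l}(u)+[0,\delta_l)+\Z\big\},$$
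and let $F_0$ be the union of the $F_u$ over all generations. The set $F_u$ occupies the proportion $\delta_l$ of each lattice interval in $Z_u$. In particular, $|F_u|=\delta_l|Z_u|$ for every choice of $h$.

Let $\nu=K^m1_E$, which is balanced. For $x\in J_v$, with $v$ of generation $m$, choose the frequency
$$\xi(x)=2\pi P\,a_{\Delta_{\ge1}}(v).$$
Define
$$G(y)=\int\frac{e^{i\xi(x)y}\,\nu(x)}{y-x}\,dx,\qquad y\in F_0 .$$

Fix $u$ of generation $l$ and $y\in F_u$. If $v\in\N(u)$, then $u$ and $v$ agree on $\Delta_{<l}$, so
$$a_{\Delta_{\ge1}}(v)=a_{\Delta_{<l}}(u)+a_{\Delta_{\ge l}}(v).$$
The number $\gamma_u=e\big(a_{\Delta_{<l}}(u)\,b_{\Delta_l}(u)\big)$ has modulus one and does not depend on $v$. By \eqref{e.round},
$$\big|\overline{\gamma_u}\,e^{i\xi(x)y}-\epsilon(u,v)\big|\le\rho_{u,v},\qquad x\in J_v,\ v\in\N(u).$$
Lemma~\ref{l.kernel}(2), applied with $z=y$ and $\lambda=\nu$, now gives
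$$|G(y)|\ge t_lK^{l-1}\Big(\frac3{16}-\sum_{v\in\N(u)}\pi_{u,v}\rho_{u,v}\Big),\qquad y\in F_u .$$
Integrate over $F_u$, sum over $u$, and take expectations. By \eqref{e.eighth} and \eqref{e.sizes},
$$\E\int_{F_0}|G|\ \ge\ \sum_{l=1}^m\delta_l\,|Z^l|\,\frac{t_lK^{l-1}}8=\frac{4^{-R}\,\Sigma}{64}.$$

Fix a choice of $h$ for which $\int_{F_0}|G|\ge4^{-R}\Sigma/64$. One of the positive and negative parts of $\operatorname{Re}G$ and $\operatorname{Im}G$ has at least a quarter of this integral. Let $F\subset F_0$ be the set where that part is nonzero. Since $F$ is at positive distance from $E$, Fubini's theorem gives
\begin{equation}\label{e.lower}
\int\nu\,\C1_F\ \ge\ \int\nu(x)\Big|\int_F\frac{e^{i\xi(x)y}}{x-y}\,dy\Big|\,dx\ \ge\ \Big|\int_FG\Big|\ \ge\ \frac{4^{-R}\,\Sigma}{256}.
\end{equation}
In particular, $F$ has positive measure.

\subsection{The weight}\label{subs.weight}
Let $g$ equal $\delta_l^{-1}$ on $F_0\cap Z^l$, for $1\le l\le m$, and $0$ elsewhere. Put $A=2R$. Then $\nu\le K^n\le e^A$ and $g\le4^R\le e^A$. Define
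$$w_1=1+M\nu+A\nu,\qquad w_2=1+g+A^{-1}Mg,\qquad w=w_1/w_2 .$$
By Lemma~\ref{l.weights}, both $[w_1]_{A_1}$ and $[w_2]_{A_1}$ are $O(A)$. For a general quotient of two such weights this would only give $[w]_{A_2}\lesssim A^2$. Here we do better, because on each interval only one of the two factors matters.

\begin{lemma}\label{l.A2}
We have $[w]_{A_2}\lesssim A$.
\end{lemma}

\begin{proof}
The average of $g$ over each lattice interval is at most $1$. Hence
\begin{equation}\label{e.gavg}
\<g\>_I\le3\qquad\text{whenever }|I|\ge1/P .
\end{equation}
It follows that $Mg\le3$ at every point whose distance from $F_0$ is at least $1/P$. By \eqref{e.dist},
\begin{equation}\label{e.w2}
1\le w_2(x)\le4\qquad\text{whenever }\dist(x,E)\le2/P .
\end{equation}
Now let $I$ be any interval.

\textit{Case $|I|\ge1/P$.} By \eqref{e.gavg} we have $g_I^*\le3$, so \eqref{e.Mg} gives $\<w_2\>_I\lesssim1$. Since $w_2\ge1$,
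$$\<w\>_I\<w^{-1}\>_I\le\<w_1\>_I\,\frac{\<w_2\>_I}{\operatorname{ess\,inf}_Iw_1}\lesssim[w_1]_{A_1}.$$

\textit{Case $|I|<1/P$ and $\dist(I,E)\le1/P$.} Here \eqref{e.w2} holds on all of $I$. Therefore $\<w\>_I\<w^{-1}\>_I\le4[w_1]_{A_1}$.

\textit{Case $|I|<1/P$ and $\dist(I,E)>1/P$.} Here $\nu=0$ on $I$. An interval $B$ that meets both $I$ and $E$ satisfies $|B\cup I|\le2|B|$. Hence $M\nu(y)\le2M\nu(y')$ for all $y,y'\in I$. Thus $w_1$ varies on $I$ by at most a factor $2$, and $\<w\>_I\<w^{-1}\>_I\le2[w_2]_{A_1}$.
\end{proof}

\subsection{Conclusion on the line}\label{subs.end}
On $F_0\cap Z^l$ we have $w_2\ge\delta_l^{-1}$, and $w_1\le18K^{l-1}$ by Lemma~\ref{l.kernel}(1). This set has measure $\delta_l|Z^l|$. Therefore
\begin{equation}\label{e.wF}
w(F)\le w(F_0)\le\sum_{l=1}^m18K^{l-1}\,\delta_l^2\,|Z^l|\le3\cdot16^{-R}\,\Sigma .
\end{equation}

On $E$ we have $1\le\nu$ and $M\nu\le\nu$. With \eqref{e.w2} this gives
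$$\tfrac14A\nu\le w\le3A\nu\quad\text{on }E,\qquad w(E)\le3A .$$
Combining \eqref{e.kolm}, \eqref{e.lower} and \eqref{e.wF}, we obtain
\begin{equation}\label{e.final}
\|\C1_F\|_{L^{2,\infty}(w)}\ge\frac{A/4}{2(3A)^{1/2}}\int\nu\,\C1_F\gtrsim A^{1/2}\,4^{-R}\,\Sigma\gtrsim(A\Sigma)^{1/2}\,w(F)^{1/2}.
\end{equation}
Since $A=2^{12}n$, this estimate and Lemma~\ref{l.A2} prove \eqref{e.goal}. Hence \eqref{e.main} holds.

\subsection{Fourier series}\label{subs.circle}
By dilation we may take the circle to be $\R/4\Z$, represented by $[-\frac32,\frac52)$. We restrict $w$ to this interval and view it as a weight on the circle.

Since $\int\nu=1$ and $\int g\le1$, the weight $w$ is comparable to $1$ outside $[-\frac12,\frac32]$. This controls the arcs of length at most $1$ that contain the point $-\frac32$. Longer arcs are controlled by the averages over the whole of $[-\frac32,\frac52)$. All remaining arcs are intervals of the line. So the periodic weight also has $A_2$ characteristic $O(n)$.

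For $|z|\le1$, the Dirichlet kernel of $\R/4\Z$ is
$$D_N(z)=\frac{\sin\big(\frac\pi2(N+\frac12)z\big)}{4\sin(\pi z/4)}=\frac{\sin\big(\frac\pi2(N+\frac12)z\big)}{\pi z}+O(1),$$
uniformly in $N$. Let $\Lambda\in\frac\pi2(\Z+\frac12)$ be large. The function $\xi$ takes finitely many values, all in $2\pi\Z$. So for $x\in E$ we may define a positive integer $N(x)$ by
$$\tfrac\pi2\big(N(x)+\tfrac12\big)=\Lambda-\xi(x).$$
Put $f_\Lambda(y)=e^{i\Lambda y}1_F(y)$, and write the sine as a difference of two exponentials. For $x\in E$ this gives
$$|S_{N(x)}f_\Lambda(x)|\ge\frac1{2\pi}\Big|\int_F\frac{e^{i\xi(x)y}}{x-y}\,dy\Big|-\frac1{2\pi}\Big|\int_F\frac{e^{i(2\Lambda-\xi(x))y}}{x-y}\,dy\Big|-O(|F|).$$

The second term tends to $0$ boundedly on $E$ as $\Lambda\to\infty$, by the Riemann--Lebesgue lemma and \eqref{e.dist}. The third is negligible for large $n$, because $|F|\le\delta_m=4^{-R}\sqrt n$. By \eqref{e.lower}, for large $n$ and $\Lambda$,
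$$\int\nu(x)\,|S_{N(x)}f_\Lambda(x)|\,dx\gtrsim4^{-R}\,\Sigma .$$
For a suitable unimodular function $\theta$, the left side equals $\int f_\Lambda\,G'$, where
$$G'(y)=\int\nu(x)\theta(x)D_{N(x)}(x-y)\,dx.$$
Hence $\int_F|G'|\gtrsim4^{-R}\Sigma$. As in Section~\ref{subs.lower}, some subset $F'\subset F$ satisfies $|\int_{F'}G'|\gtrsim4^{-R}\Sigma$. Therefore
$$\int\nu\,\sup_N|S_N1_{F'}|\gtrsim4^{-R}\,\Sigma .$$
The argument for \eqref{e.final} now applies, with $F'$ in place of $F$ and the maximal partial sum in place of $\C$. This completes the proof of Theorem~\ref{t.main}. \qed

\section{Proof of Theorem~\ref{t.dual}}\label{s.dual}

We keep the sequence $(t_l)$ of Section~\ref{subs.reduct} and the value $A=2R$, and we let $h$ be random again. The roles of $E$ and the sets $Z^l$ are now exchanged. The function lives in $E$, and its Carleson function is large on each $Z^l$.

For $v$ of generation $m$, let $y_v$ be the left endpoint of $J_v$, and let $\beta_v$ be the fractional part of $b_{\Delta_{\ge1}}(v)$. Put
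$$Y_v=y_v+P^{-1}\big[\beta_v,\ \beta_v+4^{-R}\big),\qquad\mu=2K^m4^R\sum_v1_{Y_v}.$$
Since $|J_v|=2/P$, we have $Y_v\subset J_v$. Each $Y_v$ carries mass $2^{-T_m}$. So $\mu$ is a balanced probability density, and $\mu\le2K^n4^R\le e^A$.

Let $x\in Z_u$, with $u$ of generation $l$. Choose the frequency $\xi=2\pi P\,a_{\Delta_l}(u)$. For $v\in\N(u)$ we have
$$b_{\Delta_{\ge1}}(v)=b_{\Delta_{<l}}(u)+b_{\Delta_{\ge l}}(v).$$
Put $\gamma'_u=e\big(a_{\Delta_l}(u)\,b_{\Delta_{<l}}(u)\big)$, which does not depend on $v$. Since $Py_v\in\Z$, estimate \eqref{e.round} gives
$$\big|-\overline{\gamma'_u}\,e^{i\xi y}-\epsilon(u,v)\big|\le\rho'_{u,v},\qquad y\in Y_v,\ v\in\N(u).$$
Apply Lemma~\ref{l.kernel}(2) with $z=x$ and $\lambda=\mu$, and then \eqref{e.eighth}. This yields
$$\E\,\C\mu(x)\ge\tfrac18\,t_lK^{l-1},\qquad x\in Z^l .$$

By Lemma~\ref{l.kernel}(1), $M\mu\le17K^{l-1}$ on $Z^l$ for every choice of $h$. The Cauchy--Schwarz inequality and \eqref{e.sizes} now give
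$$\E\sum_{l=1}^m\int_{Z^l}\frac{(\C\mu)^2}{M\mu}\ \ge\ \sum_{l=1}^m|Z^l|\,\frac{(t_lK^{l-1}/8)^2}{17K^{l-1}}\ \gtrsim\ \Sigma .$$
Fix a choice of $h$ for which the sum of the integrals is at least its expectation.

Put $\sigma=1+M\mu+A\mu$ and $w=1/\sigma$. By Lemma~\ref{l.weights}, $[\sigma]_{A_1}\lesssim A$. On $Z^l$ we have $\mu=0$ and $M\mu\ge1$, so $\sigma\le2M\mu$ there. Consequently
$$\|\C\mu\|_{L^2(w)}^2\gtrsim\Sigma,\qquad\|\mu\|_{L^2(w)}^2\le\int\frac{\mu^2}{A\mu}=\frac1A ,$$
where the last integral is taken over $\{\mu>0\}$.

Given $Q$, choose $n=4^k$ comparable to $Q$ and small enough that $A\le Q$ and $[\sigma]_{A_1}\le Q$. Both assertions of Theorem~\ref{t.dual} then follow from \eqref{e.Sigma}. \qed

\begin{remark}\label{r.hilbert}
Let $\mu\le e^Q$ be any probability density on $[0,1]$, with $Q\ge1$, and let $w=(1+M\mu+Q\mu)^{-1}$. Then $[w]_{A_2}\lesssim Q$ by Lemma~\ref{l.weights}, and $\|\mu\|_{L^2(w)}^2\le1/Q$. The linear bound of \cite{petermichl} for the Hilbert transform $H$ gives
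$$\int_{[0,1]\cap\{\mu=0\}}\frac{|H\mu|^2}{M\mu}\lesssim Q .$$
So the logarithm in \eqref{e.dual} is due to the supremum over frequencies.
\end{remark}

\end{document}
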